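\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\mH}{{\mathbb H}}
\newcommand{\mR}{{\mathbb R}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{Logarithmic Potentials of Arbitrary Mass and Quasiconformal Jacobians on the Heisenberg Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\mH$ be the Heisenberg group of dimension $2n+1$. For $n=1$, Austin proved that if $\mu$ is a sufficiently small signed measure, $\Lambda_\mu$ its logarithmic potential, and $g$ a quasiconformal mapping, then $e^{(n+1)\Lambda_\mu\circ g}$ is comparable to a quasiconformal Jacobian. We prove, for every $n$ and every finite $\mu$, that this conclusion holds if and only if the weight is doubling. When $g$ is the identity, this happens exactly when the total mass of $\mu$ and the mass of each atom are less than $2$. That settles a conjecture of Austin in its correct form, and gives the sharp criterion for $e^{\Lambda_\mu}g_0$ to be bi-Lipschitz equivalent to the standard sub-Riemannian metric $g_0$. The method also applies to all functions in the critical horizontal Sobolev space, and to Euclidean space. It consists of an iteration of radial stretch mappings, indexed by the mass of a measure rather than by time.
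\end{abstract}

\section{Introduction}

In this paper we solve the quasiconformal Jacobian problem on the Heisenberg groups for all weights that come from logarithmic potentials of finite measures. Throughout, $n\geq1$ is fixed, $\mH=\mH^n$ carries the Kor\'anyi metric $d$ and Lebesgue measure, and $Q=2n+2$ is its Hausdorff dimension.

A homeomorphism $f:\mH\to\mH$ is quasiconformal if
\[
H_f(p)=\limsup_{r\to0}\frac{\max_{d(p,q)=r}d(f(p),f(q))}{\min_{d(p,q)=r}d(f(p),f(q))}
\]
is bounded, and $K$-quasiconformal if in addition $H_f\leq K$ almost everywhere. Its Jacobian $J_f$ is its volume derivative. We say that a weight $\omega\geq0$ is \emph{comparable to a quasiconformal Jacobian} if there are $C,K'\geq1$ and a $K'$-quasiconformal mapping $f$ with
\begin{equation}\label{eq:comp}
C^{-1}\omega\leq J_f\leq C\omega\quad\text{almost everywhere.}
\end{equation}
The problem of describing these weights goes back, in $\mR^N$, to David and Semmes \cite{DS}; see also \cite{BHS1}. Such a weight must be \emph{doubling}: there is $D$ with $0<\int_{2B}\omega\leq D\int_B\omega<\infty$ for all balls $B$. In general this is far from sufficient, as the Euclidean examples of \cite{Bi,La,Se} show.

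\subsection{Statement of Main Results}

For a finite signed Borel measure $\mu=\mu_+-\mu_-$ on $\mH$, with total variation $\|\mu\|$, put
\[
\Lambda_\mu(p)=\int\log\frac{1+\|q\|}{d(p,q)}\dd\mu(q),\qquad\text{where }\|q\|=d(q,0).
\]
When $\log^+\|q\|$ is $|\mu|$-integrable, as is assumed in \cite{Au}, this differs from $-\int\log d(p,q)\dd\mu(q)$ by a constant. Constants play no role in \eqref{eq:comp}, because $f$ can be followed by a dilation. If $g$ is quasiconformal, $\Lambda_\mu\circ g$ is called a quasilogarithmic potential. We write
\[
\ell_g(p,r)=\max_{d(p,q)\leq r}d(g(p),g(q)).
\]

The main theorem of Austin's paper \cite{Au} states that for $n=1$ and each $K$ there is an $\epsilon(K)>0$ such that $e^{2\Lambda_\mu\circ g}$ satisfies \eqref{eq:comp}, with constants depending only on $K$, whenever $g$ is $K$-quasiconformal and $\|\mu\|\leq\epsilon(K)$. We replace smallness by a necessary and sufficient condition.

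\begin{thm}\label{thm:main}
Let $\mu$ be a finite signed measure on $\mH$, let $g$ be $K$-quasiconformal, and let $\omega=e^{(n+1)\Lambda_\mu\circ g}$. The following are equivalent.
\begin{enumerate}[(i)]
\item $\omega$ is comparable to a quasiconformal Jacobian.
\item $\omega$ is doubling.
\item There are $\gamma\in[0,1)$ and $b\geq0$ such that, for all $p\in\mH$ and $0<s\leq r$,
\[
\int_{\ell_g(p,s)}^{\ell_g(p,r)}\mu\big(B(g(p),\tau)\big)\frac{\dd\tau}{\tau}\leq2\gamma\log\frac rs+b .
\]
\end{enumerate}
The constants in \eqref{eq:comp} can be bounded in terms of $n$, $K$, $\|\mu\|$ and the doubling constant of $\omega$.
\end{thm}

Condition (iii) leads to sharp thresholds for the mass. Say that $g$ has \emph{growth exponent} $\beta$, with constant $C_g\geq1$, if $\ell_g(p,r)\leq C_g(r/s)^\beta\ell_g(p,s)$ for all $p$ and all $0<s\leq r$.

\begin{thm}\label{thm:sharp}
Let $\mu$ be a finite signed measure on $\mH$.
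\begin{enumerate}[(a)]
\item The weight $e^{(n+1)\Lambda_\mu}$ is comparable to a quasiconformal Jacobian if and only if $\mu(\mH)<2$ and $\mu(\{p\})<2$ for every $p\in\mH$.
\item Let $g$ be $K$-quasiconformal with growth exponent $\beta$. If $\beta\mu_+(\mH)\leq2\gamma<2$ and $\|\mu\|\leq N$, then $e^{(n+1)\Lambda_\mu\circ g}$ satisfies \eqref{eq:comp} with $C=K'=e^{c\|\mu\|}$, where $c=c(n,K,C_g,\gamma,N)$.
\item For every $\beta\geq1$ there are a quasiconformal $g$ with growth exponent $\beta$ and a positive $\mu$ with $\beta\mu(\mH)=2$ for which $e^{(n+1)\Lambda_\mu\circ g}$ is not locally integrable.
\end{enumerate}
\end{thm}

Every $K$-quasiconformal mapping has a growth exponent, with $\beta$ and $C_g$ depending only on $n$ and $K$. For $n=1$ one may take $\beta=K^{2/3}$; see \cite[Section 3]{Au}. So (b) contains Austin's theorem, with any $\epsilon(K)<2K^{-2/3}$, and it allows a negative part of any finite size. Austin conjectured \cite[Section 1.3]{Au} that $\mu(\mH)<2$ should suffice. Part (a) confirms this for logarithmic potentials with no atom of mass $2$ or more. Parts (a) and (c) show that the condition on atoms cannot be dropped and that in general the threshold must depend on $g$.

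Both theorems follow from a result that does not mention potentials. For $u\in L^1_{\mathrm{loc}}$ and a ball $B=B(p,r)$, let $u_B=u(p,r)$ be the mean of $u$ over $B$, and let $\osc(u,B)$ be the mean of $|u-u_B|$ over $B$. Given $A>0$ and $0<\alpha\leq1$, we write $u\in\cO(A,\alpha)$ if there is a Borel probability measure $\nu$ on $\mH$ with
\begin{equation}\label{eq:class}
\osc(u,B)\leq A\big(\nu(LB)+L^{-1}\big)^\alpha\quad\text{for all balls $B$ and all $L\geq1$.}
\end{equation}

\begin{thm}\label{thm:general}
Let $u\in\cO(A,\alpha)$ and $\omega=e^{Qu}$. The following are equivalent.
\begin{enumerate}[(i)]
\item $\omega$ is comparable to a quasiconformal Jacobian.
\item $\omega$ is doubling.
\item There are $\gamma\in[0,1)$ and $b\geq0$ such that
\begin{equation}\label{eq:growth}
u(p,s)-u(p,r)\leq\gamma\log\frac rs+b\quad\text{for all $p\in\mH$ and $0<s\leq r$.}
\end{equation}
\end{enumerate}
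Under (ii), $\gamma$ and $b$ depend only on $n$, $A$, $\alpha$ and the doubling constant. Under (iii), \eqref{eq:comp} holds with $C=K'=e^{cA}$, where $c=c(n,\alpha,\gamma,b)$.
\end{thm}

For functions in a critical Sobolev or Besov space no further condition is needed.

\begin{cor}\label{cor:sob}
Let $u\in L^1_{\mathrm{loc}}$. Suppose that $\int|\nabla_Hu|^Q<\infty$, or that
\[
\iint\frac{|u(p)-u(q)|^\theta}{d(p,q)^{2Q}}\dd p\dd q<\infty
\]
for some $1<\theta<\infty$. Then $e^{Qu}$ is comparable to a quasiconformal Jacobian. The constants depend only on $n$, the value of the integral and, in the second case, $\theta$.
\end{cor}

The closest earlier results, apart from \cite{Au}, are Euclidean. Bonk, Heinonen, and Saksman \cite{BHS2} proved the small-mass theorem on which \cite{Au} is modeled. Wang \cite{W1} reached the sharp bound on the total mass for measures with a continuous density, by composing a radial stretch with a mapping supplied by \cite{BHS2}. Her constant of comparability depends on the individual measure. She later obtained the strong $A_\infty$ property with constants depending only on the masses of $\mu_\pm$ \cite{W2}. In the plane, the uniform bi-Lipschitz theorem is due to Bonk and Lang \cite{BL}, and Sobolev conformal factors were treated in \cite{BHS1}. In higher dimensions, exponentials of critical Sobolev and Besov functions were shown to be strong $A_\infty$ weights in \cite{BHS1,Co}.

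Our proofs work in $\mR^N$ as well (Remark \ref{rem:euclid}). As far as we know, for $N\geq3$ the Euclidean forms of Theorems \ref{thm:main}, \ref{thm:sharp}(b) and \ref{thm:general}, and of Corollary \ref{cor:sob}, are also new.

\subsection{Outline}

Sections \ref{sec:not} and \ref{sec:qc} fix notation and list the known facts we need. In Section \ref{sec:pot} we show that quasilogarithmic potentials satisfy \eqref{eq:class}, and we compute their averages.

The constructions of \cite{BHS2,Au} flow along a vector field built from the whole potential. The dilatation produced so far enters the estimate for the next time step, and small mass is what keeps this feedback under control. We use only one flow, that of a smooth cut-off of the dilation field. In Section \ref{sec:flow} it produces radial stretch mappings with an arbitrary admissible profile. Radial stretches of $\mH^1$ with a power profile are due to Miner \cite{Mi} and to Balogh, F\"assler, and Platis \cite{BFP}. Cutting off the potential of a contact field is a standard device; see \cite{KR2,FLP}.

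Section \ref{sec:level} contains the main idea. Let $h_j(p)$ be the radius at which balls centered at $p$ acquire $\nu$-mass $2^{-j}$. A ball of mass at most $2^{-j}$ cannot contain two disjoint balls of mass greater than $2^{-j-1}$. Hence $h_{j+1}$ is much smaller than $h_j$ only near finitely many well separated points, and near each of them it is essentially radial. The change in the averages of $u$ from level $j$ to level $j+1$ can therefore be realized by radial stretches with \emph{disjoint} supports. The error is of order $(j+1)2^{-j\alpha}$, regardless of what happens at other levels.

In Section \ref{sec:it} we compose these mappings, sum the errors, and pass to a limit by the compactness argument used in \cite{BHS2,Au}. Section \ref{sec:metric} treats weighted metrics.

\subsection{Geometric Applications}

Let $g_0$ be the standard sub-Riemannian metric of $\mH$. Austin proved for $n=1$ that $e^{\Lambda_\mu}g_0$ is bi-Lipschitz equivalent to $g_0$ if $\Lambda_\mu$ is continuous and $\|\mu\|$ is small. Wang and Yang \cite{WY1,WY2} studied contact forms on $\mH^1$ whose conformal factor is a logarithmic potential of the $Q'$-curvature. They obtained $A_1$ and strong $A_\infty$ estimates when the positive part of the total curvature is subcritical, but these estimates do not provide a parametrization. We obtain the full Heisenberg counterpart of the bi-Lipschitz theorem of \cite{BHS2,W1}.

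\begin{thm}\label{thm:geom}
Let $\mu$ be a finite signed measure such that $\Lambda_\mu$ is real-valued and continuous. Then $(\mH,e^{\Lambda_\mu}g_0)$ is bi-Lipschitz equivalent to $(\mH,g_0)$ if and only if $\mu(\mH)<2$. If $\mu_+(\mH)\leq2\gamma<2$ and $\|\mu\|\leq N$, the bi-Lipschitz constant depends only on $n$, $\gamma$ and $N$.
\end{thm}

\section{Background and Notation}\label{sec:not}

\subsection{The Heisenberg Group}

We write points of $\mH$ as $(x,y,t)\in\mR^n\times\mR^n\times\mR$, with product
\[
(x,y,t)(x',y',t')=\big(x+x',\,y+y',\,t+t'+2(x'\cdot y-x\cdot y')\big).
\]
The metric is $d(p,q)=\|q^{-1}p\|$, where $\|(x,y,t)\|^4=(|x|^2+|y|^2)^2+t^2$. Left translations are isometries, and the dilation $\delta_r(x,y,t)=(rx,ry,r^2t)$ multiplies distances by $r$. A ball of radius $r$ has measure $c_nr^Q$. The points $e_s=((s,0,\dots,0),0,0)$ satisfy $d(pe_s,pe_{s'})=|s-s'|$ for every $p$.

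The fields $X_i=\partial_{x_i}+2y_i\partial_t$ and $Y_i=\partial_{y_i}-2x_i\partial_t$ span the horizontal bundle and are orthonormal for $g_0$. We write $\nabla_H$ for the horizontal gradient. The Carnot--Carath\'eodory distance $\rho$ of $g_0$ is comparable to $d$.

A smooth local diffeomorphism $f$ is contact if it preserves the horizontal bundle. In that case $D_Hf$ denotes the matrix of its differential on that bundle, in the frame $X_i,Y_i$. For smooth $\phi$, the flow of
\begin{equation}\label{eq:field}
v_\phi=\phi\,\partial_t+\tfrac14\sum_i\big((X_i\phi)Y_i-(Y_i\phi)X_i\big)
\end{equation}
consists of contact mappings \cite{KR1,KR2}. For $\phi=2t$ this field is $\sum_i(x_i\partial_{x_i}+y_i\partial_{y_i})+2t\partial_t$, whose time-$a$ flow is $\delta_{e^a}$.

\subsection{Notation}

Balls are open, $B(r)=B(0,r)$, and $LB$ is the ball with the center of $B$ and $L$ times its radius. The symbols $\lesssim$ and $\simeq$ hide constants whose dependence is stated where they are used. We often use that
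\begin{equation}\label{eq:means}
|u_{B'}-u_B|\leq\frac{|B|}{|B'|}\osc(u,B)\qquad\text{if }B'\subset B.
\end{equation}

For $a\in\mR$ and $\epsilon\geq0$, let $\Sigma(a,\epsilon)$ be the set of matrices whose singular values all lie in $[e^{a-\epsilon},e^{a+\epsilon}]$. Then
\begin{equation}\label{eq:sigma}
\Sigma(a,\epsilon)\,\Sigma(a',\epsilon')\subset\Sigma(a+a',\epsilon+\epsilon'),\qquad\Sigma(a,\epsilon)\subset\Sigma(a',\epsilon+|a-a'|).
\end{equation}

\section{Quasiconformal Mappings of $\mH$}\label{sec:qc}

We use the following known facts. In (Q2) and (Q3), $f$ is $K$-quasiconformal and all constants depend only on $n$ and $K$.

\begin{enumerate}[(Q1)]
\item Compositions of quasiconformal mappings are quasiconformal. If $f$ is a smooth contact diffeomorphism near $p$ and $D_Hf(p)\in\Sigma(a,\epsilon)$, then $H_f(p)\leq e^{2\epsilon}$ and $|\log J_f(p)-Qa|\leq Q\epsilon$.

\item There are $M,\kappa\geq1$ such that, whenever $w\neq p$,
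\[
\frac{d(f(p),f(q))}{d(f(p),f(w))}\leq M\max\{\tau^\kappa,\tau^{1/\kappa}\},\qquad\tau=\frac{d(p,q)}{d(p,w)}.
\]

\item $|f(E)|=\int_EJ_f$ for measurable $E$, and there are $\theta>1$ and $C_1$ such that, for every ball $B$,
\[
\Big(\frac1{|B|}\int_BJ_f^\theta\Big)^{1/\theta}\leq\frac{C_1}{|B|}\int_BJ_f .
\]

\item Let $f_m$ be $K$-quasiconformal, with $f_m(0)=0$ and with $\int_{B(1)}J_{f_m}$ bounded away from $0$ and $\infty$. Then a subsequence converges locally uniformly to a $K$-quasiconformal mapping $f$. Along it, $\int\xi J_{f_m}\to\int\xi J_f$ for every $\xi\in C_0^\infty$.
\end{enumerate}

By (Q2), $f$ has growth exponent $\kappa$ with constant $M$. Also $f(B(p,r))$ contains the ball of radius $\ell_f(p,r)/M$ about $f(p)$. With (Q3) this gives
\begin{equation}\label{eq:vol}
\int_{B(p,r)}J_f\simeq\ell_f(p,r)^Q\simeq d(f(p),f(q))^Q\qquad\text{if }d(p,q)=r.
\end{equation}
In particular, $J_f$ is doubling.

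\medskip
\noindent\textbf{Notes to Section \ref{sec:qc}:} These facts belong to the theory of Kor\'anyi and Reimann \cite{KR2}. For quasisymmetry see also \cite{HK}, and for its power form and the compactness theorem see \cite[Chapters 10 and 11]{He}. The convergence of the Jacobians in (Q4) follows from $\int\xi J_{f_m}=\int\xi\circ f_m^{-1}$. A summary for $n=1$ is in \cite[Section 3]{Au}.

\section{Averages of Quasilogarithmic Potentials}\label{sec:pot}

In this section $g$ is $K$-quasiconformal, $\kappa$ is its exponent in (Q2), $\ell=\ell_g$, and constants depend only on $n$ and $K$. For $q\in\mH$ let $\lambda_q(w)=\log d(g(w),q)$.

\begin{lem}\label{lem:kernel}
Let $B=B(p,r)$ and $z=g^{-1}(q)$. Then
\begin{equation}\label{eq:ker}
\frac1{|B|}\int_B\big|\lambda_q(w)-\log\max\{d(g(p),q),\ell(p,r)\}\big|\dd w\lesssim1.
\end{equation}
If $L\geq2$ and $z\notin LB$, then $\osc(\lambda_q,B)\lesssim L^{-1/\kappa}$.
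\end{lem}

\begin{proof}
Suppose $z\notin LB$ with $L\geq2$, and let $d(p,w)\leq r$. By (Q2) based at $z$, we have $d(g(w),q)\simeq d(g(p),q)$. By (Q2) based at $p$, we have $d(g(p),g(w))\lesssim L^{-1/\kappa}d(g(p),q)$. Hence $|\lambda_q(w)-\lambda_q(p)|\lesssim L^{-1/\kappa}$ and $\ell(p,r)\lesssim d(g(p),q)$. Both assertions follow in this case.

Suppose now that $z\in2B$. Then $d(g(p),q)\lesssim\ell(p,r)$ by (Q2), so $d(g(w),q)\lesssim\ell(p,r)$ for $w\in B$. Choose $w'$ with $d(p,w')\leq r$ and $d(g(p),g(w'))=\ell(p,r)$. The points $p$, $w$ and $w'$ lie within $3r$ of $z$. So (Q2) based at $z$ gives
\[
\ell(p,r)\leq d(g(p),q)+d(g(w'),q)\lesssim\Big(\frac{3r}{d(w,z)}\Big)^\kappa d(g(w),q).
\]
The mean of $\log(3r/d(w,z))$ over $w\in B$ is bounded, and \eqref{eq:ker} follows.
\end{proof}

\begin{pro}\label{pro:pot}
Let $\mu\neq0$ be a finite signed measure and $u=\frac12\Lambda_\mu\circ g$. Then $u\in\cO(C\|\mu\|,1/\kappa)$, and for $0<s\leq r$,
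\begin{equation}\label{eq:formula}
\bigg|2u(p,s)-2u(p,r)-\int_{\ell(p,s)}^{\ell(p,r)}\mu\big(B(g(p),\tau)\big)\frac{\dd\tau}\tau\bigg|\leq C\|\mu\|.
\end{equation}
\end{pro}

\begin{proof}
For fixed $p$ and $r$, the function
\[
q\mapsto\log\max\{d(g(p),q),\ell(p,r)\}-\log(1+\|q\|)
\]
is bounded. So \eqref{eq:ker} shows that $u$ is locally integrable, and it justifies the uses of Fubini's theorem below.

Let $\nu(E)=|\mu|(g(E))/\|\mu\|$. By Lemma \ref{lem:kernel}, for every $L\geq1$,
\[
\osc(u,B)\leq\int\osc(\lambda_q,B)\dd|\mu|(q)\lesssim\|\mu\|\big(\nu(LB)+L^{-1/\kappa}\big)\lesssim\|\mu\|\big(\nu(LB)+L^{-1}\big)^{1/\kappa}.
\]
By \eqref{eq:ker}, $2u(p,s)-2u(p,r)$ differs by at most $C\|\mu\|$ from
\[
\int\log\frac{\max\{d(g(p),q),\ell(p,r)\}}{\max\{d(g(p),q),\ell(p,s)\}}\dd\mu(q)=\int\int_{\ell(p,s)}^{\ell(p,r)}\mathbf 1_{\{d(g(p),q)<\tau\}}\frac{\dd\tau}\tau\dd\mu(q).
\]
This is the integral in \eqref{eq:formula}.
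\end{proof}

\section{A Quasiconformal Flow and Radial Stretch Mappings}\label{sec:flow}

Fix $\chi\in C_0^\infty(B(1))$ with $\chi=1$ on $B(3/4)$. Let $(\Phi_a)_{a\in\mR}$ be the flow of the field \eqref{eq:field} with $\phi=2t\chi$. Each $\Phi_a$ is a smooth contact diffeomorphism of $\mH$, equal to the identity off the support of $\chi$.

\begin{lem}\label{lem:flow}
If $\max\{1,e^a\}\|p\|\leq1/2$, then $\Phi_a(p)=\delta_{e^a}(p)$. There is $c_0=c_0(n)$ such that $D_H\Phi_a(p)\in\Sigma(0,c_0|a|)$ for all $a$ and $p$.
\end{lem}

\begin{proof}
In the first situation, the dilation orbit from $p$ to $\delta_{e^a}(p)$ stays in $B(3/4)$, where our field is the dilation field.

The matrix $D_H\Phi_a(p)$ is smooth in $(a,p)$, and it is the identity when $a=0$ or $p\notin B(1)$. This gives the second assertion for small $|a|$. The group law and \eqref{eq:sigma} extend it to all $a$.
\end{proof}

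\begin{pro}\label{pro:radial}
Let $y\in\mH$, $r_0>0$, $\epsilon>0$, $\gamma\in[0,1)$ and $b\geq0$. Suppose that $a:(0,r_0]\to\mR$ satisfies $a(r_0)=0$ and, for $0<s\leq r\leq r_0$,
\begin{equation}\label{eq:profile}
|a(s)-a(r)|\leq\epsilon\Big(1+\log\frac rs\Big),\qquad a(s)-a(r)\leq\gamma\log\frac rs+b.
\end{equation}
Then there is a quasiconformal mapping $G$ that fixes $y$, is the identity off a compact subset of $B(y,r_0)$, and is a smooth contact diffeomorphism of $\mH\setminus\{y\}$, such that
\[
D_HG(p)\in\Sigma\big(a(d(p,y)),\,c_1\epsilon\big)\qquad\text{for }0<d(p,y)<r_0.
\]
Here $c_1=c_1(n,\gamma,b)$.
\end{pro}

\begin{proof}
After a left translation we may take $y=0$. Put
\[
N=(2e^b)^{1/(1-\gamma)}\geq2,\qquad r_k=N^{-k}r_0,\qquad a_k=a(r_{k+1})-a(r_k).
\]
By \eqref{eq:profile},
\begin{equation}\label{eq:ak}
|a_k|\leq\epsilon(1+\log N),\qquad e^{a_k}\leq N^\gamma e^b=N/2.
\end{equation}
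The mapping $\Psi_k=\delta_{r_k}\circ\Phi_{a_k}\circ\delta_{1/r_k}$ is the identity off a compact subset of $B(r_k)$, so it maps that ball onto itself. By Lemma \ref{lem:flow} and \eqref{eq:ak}, it is the dilation by $e^{a_k}$ on $\overline{B}(r_{k+1})$. By induction, $\Psi_0\circ\dots\circ\Psi_{k-1}$ is the dilation by $e^{a(r_k)}$ on $\overline B(r_k)$.

Near any $p\neq0$, the compositions $\Psi_0\circ\dots\circ\Psi_k$ do not depend on $k$ once $k$ is large. Let $G$ be their limit, with $G(0)=0$. Then
\begin{equation}\label{eq:shell}
G=\delta_{\exp a(r_k)}\circ\Psi_k\qquad\text{on the shell }r_{k+1}\leq\|p\|\leq r_k.
\end{equation}
So $G$ maps this shell homeomorphically onto the shell $r'_{k+1}\leq\|p\|\leq r'_k$, where $r'_k=e^{a(r_k)}r_k$. By \eqref{eq:ak}, the ratios $r'_{k+1}/r'_k=e^{a_k}/N$ are at most $1/2$ and are bounded away from $0$. Hence $G$ is a homeomorphism of $\mH$, and $H_G(0)<\infty$.

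On the shell in \eqref{eq:shell} we have $D_HG(p)\in\Sigma(a(r_k),c_0|a_k|)$ and $|a(\|p\|)-a(r_k)|\leq\epsilon(1+\log N)$. This gives the stated estimate with $c_1=(c_0+1)(1+\log N)$. By (Q1), $H_G$ is bounded.
\end{proof}

\section{Passing from One Mass Level to the Next}\label{sec:level}

Throughout this section, $u\in\cO(A,\alpha)$ satisfies \eqref{eq:growth}, $\nu$ is as in \eqref{eq:class}, and $R>0$ is fixed. The letter $C$ denotes constants depending only on $n$. For $j\geq0$ define
\[
h_j(p)=\sup\{r\in[0,R]:\nu(B(p,r))\leq2^{-j}\},\qquad\sigma_j=2^{-j}h_j,\qquad\epsilon_j=2^{-j\alpha}A,
\]
where $B(p,0)=\emptyset$. Each $h_j$ is $1$-Lipschitz, $h_0\equiv R$, and $h_{j+1}\leq h_j$. Moreover,
\begin{equation}\label{eq:mass}
\nu\big(B(p,h_j(p))\big)\leq2^{-j},\qquad\nu(B(p,r))>2^{-j}\quad\text{if }h_j(p)<r\leq R.
\end{equation}
If $h_j(p)=0$ then $\nu(\{p\})\geq2^{-j}$, so $h_j$ has only finitely many zeros. Off these zeros we define the level-$j$ approximation of $u$ by
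\[
U_j(p)=u(p,\sigma_j(p)).
\]

\begin{lem}\label{lem:incr}
If $0<s\leq r\leq2\sigma_j(p)$ and $d(p,q)\leq r$, then
\begin{align}
|u(p,s)-u(p,r)|&\leq C\epsilon_j\big(1+\log(r/s)\big),\label{eq:vert}\\
|u(q,r)-u(p,r)|&\leq C\epsilon_j.\label{eq:hor}
\end{align}
\end{lem}

\begin{proof}
We claim that $\osc(u,B(p,\tau))\leq5\epsilon_j$ for $\tau\leq4\sigma_j(p)$. If $j\geq2$, take $L=2^{j-2}$ in \eqref{eq:class}. Then $L\tau\leq h_j(p)$, and the claim follows from \eqref{eq:mass}. If $j\leq1$, take $L=1$.

Now \eqref{eq:vert} follows by applying \eqref{eq:means} to a chain of concentric balls whose consecutive radii differ by a factor of at most $2$. For \eqref{eq:hor}, compare both means with $u(p,2r)$.
\end{proof}

\begin{pro}\label{pro:step}
For each $j\geq0$ there is a quasiconformal mapping $G_j$ with $d(G_j(p),p)\leq2^{-j}R/5$ for all $p$, and with the following property. For all $p$ outside a finite set, $G_j$ is a smooth contact diffeomorphism near $p$, the numbers $U_{j+1}(p)$ and $U_j(G_j(p))$ are defined, and
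\begin{equation}\label{eq:step}
D_HG_j(p)\in\Sigma\big(U_{j+1}(p)-U_j(G_j(p)),\;c_2(j+1)\epsilon_j\big).
\end{equation}
Here $c_2=c_2(n,\gamma,b)$.
\end{pro}

\begin{proof}
Write $h=h_j$, $h'=h_{j+1}$, $\sigma=\sigma_j$ and $\sigma'=\sigma_{j+1}$. Note that $\sigma\leq h$. Since $h$ is $1$-Lipschitz and $\sigma$ is a constant multiple of $h$,
\begin{equation}\label{eq:harnack}
\tfrac12\sigma(p)\leq\sigma(q)\leq\tfrac32\sigma(p)\qquad\text{if }d(p,q)\leq h(p)/2,
\end{equation}
and the same holds with $h$ in place of $\sigma$. The set on which we have to act is
\[
Z=\{p:h(p)>0\text{ and }h'(p)\leq\sigma(p)/100\}.
\]

\emph{Step 1: the structure of $Z$.} We claim that if $p,q\in Z$ and $d(p,q)\leq h(p)/2$, then
\begin{equation}\label{eq:key}
d(p,q)\leq h'(p)+h'(q)\leq\sigma(p)/40.
\end{equation}
The second inequality follows from \eqref{eq:harnack}. Suppose the first fails. Then, for small $\eta>0$, the balls $B(p,h'(p)+\eta)$ and $B(q,h'(q)+\eta)$ are disjoint and lie in $B(p,h(p))$. By \eqref{eq:mass}, each of them has mass greater than $2^{-j-1}$, while $B(p,h(p))$ has mass at most $2^{-j}$. This is a contradiction.

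By \eqref{eq:harnack} and \eqref{eq:key}, the relation $d(p,q)\leq h(p)/2$ is symmetric and transitive on $Z$, so it is an equivalence relation. The class of $p$ is $Z\cap\overline B(p,h(p)/2)$, which is compact because $h>0$ on this closed ball. In each class choose a point at which $h'$ is smallest, and let $Y$ be the set of chosen points. For $y\in Y$ put
\[
r_y=\sigma(y)/10,\qquad B_y=B(y,r_y).
\]
By \eqref{eq:key}, the balls $B_y$ cover $Z$. They are pairwise disjoint, because distinct $y,y'\in Y$ satisfy $d(y,y')>\frac12\max\{h(y),h(y')\}$. Each has mass greater than $2^{-j-1}$, because $h'(y)<r_y$. Hence $Y$ is finite.

\emph{Step 2: $h'$ is essentially radial on $B_y$.} For $p\in B_y$ let $\tau(p)=h'(y)+d(p,y)$. By \eqref{eq:harnack}, $\tau(p)\leq\sigma(y)/2\leq\sigma(p)$. We claim that
\begin{equation}\label{eq:radial}
h'(p)\leq\tau(p)\leq100\,h'(p).
\end{equation}
The first inequality holds because $h'$ is $1$-Lipschitz. If $p\notin Z$, then $100h'(p)>\sigma(p)\geq\tau(p)$. If $p\in Z$, then $p$ lies in the class of $y$. So $h'(y)\leq h'(p)$, and \eqref{eq:key} gives $d(p,y)\leq2h'(p)$. Thus $\tau(p)\leq3h'(p)$.

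\emph{Step 3: the mapping.} For $y\in Y$ and $0<s\leq r_y$ define
\[
a_y(s)=u(y,h'(y)+s)-u(y,h'(y)+r_y).
\]
For $s\leq r$ we have $1\leq(h'(y)+r)/(h'(y)+s)\leq r/s$. So \eqref{eq:vert} and \eqref{eq:growth} show that $a_y$ satisfies \eqref{eq:profile} with $\epsilon=C\epsilon_j$. Apply Proposition \ref{pro:radial} in each $B_y$, and let $G_j$ be the composition of the resulting mappings, which have disjoint supports. Then $G_j$ is quasiconformal and maps each $B_y$ onto itself. It moves points of $B_y$ by at most $2r_y\leq2^{-j}R/5$, and it fixes all other points.

\emph{Step 4: proof of \eqref{eq:step}.} We exclude the points of $Y$ and the zeros of $h$.

Suppose first that $p$ lies in no $B_y$. Then $G_j$ is the identity near $p$. Since $p\notin Z$,
\[
1\leq\sigma(p)/\sigma'(p)\leq100\cdot2^{j+1}.
\]
By \eqref{eq:vert}, $|U_{j+1}(p)-U_j(p)|\leq C(j+1)\epsilon_j$, which gives \eqref{eq:step}.

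Suppose next that $p\in B_y\setminus\{y\}$. Put $q=G_j(p)\in B_y$, $\tau=\tau(p)>0$ and $r=h'(y)+r_y$. By construction,
\begin{equation}\label{eq:built}
D_HG_j(p)\in\Sigma\big(u(y,\tau)-u(y,r),\;Cc_1\epsilon_j\big).
\end{equation}
We have $d(p,y)\leq\tau\leq\sigma(y)$. We also have $\tau\leq\sigma(p)$ and, by \eqref{eq:radial}, $1\leq\tau/\sigma'(p)\leq100\cdot2^{j+1}$. Using \eqref{eq:hor} at $y$ and \eqref{eq:vert} at $p$, we get
\[
|u(y,\tau)-U_{j+1}(p)|\leq|u(y,\tau)-u(p,\tau)|+|u(p,\tau)-u(p,\sigma'(p))|\leq C(j+1)\epsilon_j.
\]
Similarly $d(q,y)\leq r\leq\sigma(y)$, and $r\leq\sigma(q)\leq15r$ by \eqref{eq:harnack}. Using \eqref{eq:hor} at $y$ and \eqref{eq:vert} at $q$, we get
\[
|u(y,r)-U_j(q)|\leq|u(y,r)-u(q,r)|+|u(q,r)-u(q,\sigma(q))|\leq C\epsilon_j.
\]
Now \eqref{eq:step} follows from \eqref{eq:built} and \eqref{eq:sigma}.
\end{proof}

\section{Iteration and Convergence}\label{sec:it}

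\subsection{Reduction to Theorem \ref{thm:general}}

We first deduce the results on potentials and on Sobolev functions from Theorem \ref{thm:general}. We may assume $\mu\neq0$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $u=\frac12\Lambda_\mu\circ g$, so that $\omega=e^{Qu}$. By Proposition \ref{pro:pot}, Theorem \ref{thm:general} applies with $A=C\|\mu\|$ and $\alpha=1/\kappa$. By \eqref{eq:formula}, the conditions (iii) of the two theorems are equivalent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
(a) For the identity mapping, condition (iii) of Theorem \ref{thm:main} reads
\begin{equation}\label{eq:idcond}
\int_s^r\mu(B(p,\tau))\frac{\dd\tau}\tau\leq2\gamma\log\frac rs+b.
\end{equation}
If this holds, divide by $\log(r/s)$. Letting $s\to0$ with $r=1$ gives $\mu(\{p\})\leq2\gamma$. Letting $r\to\infty$ with $s=1$ gives $\mu(\mH)\leq2\gamma$.

Conversely, suppose that $\mu(\mH)<2$ and that all atoms have mass less than $2$. Only finitely many atoms have mass greater than $1$, so
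\[
m=\max\{0,\ \mu(\mH),\ \sup\nolimits_p\mu(\{p\})\}<2.
\]
Let $\eta=(2-m)/2$, and choose $R_0$ with $|\mu|(\mH\setminus B(R_0))<\eta$.

There is $\tau_0>0$ such that $\mu_+(B(p,\tau_0))\leq m+\eta$ for all $p$. Otherwise there would be points $p_k$ with $\mu_+(B(p_k,1/k))>m+\eta$. These would form a bounded sequence, and any limit point would be an atom of mass at least $m+\eta$.

If $|\tau-\|p\||>R_0$, then $B(p,\tau)$ either contains $B(R_0)$ or misses it, and so $\mu(B(p,\tau))\leq m+\eta$. Thus $\mu(B(p,\tau))\leq m+\eta$ for all $\tau$ outside an interval of length at most $2R_0$ contained in $[\tau_0,\infty)$. This gives \eqref{eq:idcond} with $2\gamma=m+\eta<2$ and $b=2R_0\|\mu\|/\tau_0$.

(b) The integral in \eqref{eq:formula} is at most $\mu_+(\mH)(\beta\log(r/s)+\log C_g)$. So $u=\frac12\Lambda_\mu\circ g$ satisfies \eqref{eq:growth} with the given $\gamma$ and with $b=b(n,K,C_g,N)$. Apply the last assertion of Theorem \ref{thm:general}, with $A=C\|\mu\|$.

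(c) Let $\mu_0$ be the unit mass at the origin. Part (a), applied to $-2(\beta-1)\mu_0$, gives a quasiconformal $g$ with $J_g(p)\simeq\|p\|^{Q(\beta-1)}$. We may assume $g(0)=0$. By \eqref{eq:vol},
\[
\ell_g(p,r)\simeq r(r+\|p\|)^{\beta-1},\qquad\|g(p)\|\simeq\|p\|^\beta.
\]
So $g$ has growth exponent $\beta$. For $\mu=(2/\beta)\mu_0$, the weight is $\|g(p)\|^{-Q/\beta}\simeq\|p\|^{-Q}$, which is not integrable near $0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sob}]
We may assume that $u$ is not constant. In both cases there are a probability measure $\nu$ and constants $A$, $\lambda\geq1$ and $\alpha<1$ such that
\begin{equation}\label{eq:notail}
\osc(u,B)\leq A\,\nu(\lambda B)^\alpha\qquad\text{for all balls }B.
\end{equation}
In the first case this follows from the Poincar\'e inequality \cite{Je},
\[
\osc(u,B)\leq C\Big(\int_{\lambda B}|\nabla_Hu|^Q\Big)^{1/Q},\qquad\lambda=\lambda(n).
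\]
In the second it follows from H\"older's inequality, which gives
\[
\osc(u,B)^\theta\leq C\int_B\int_{\mH}|u(p)-u(q)|^\theta d(p,q)^{-2Q}\dd q\dd p.
\]
By \eqref{eq:notail}, $u\in\cO(\lambda A,\alpha)$. It remains to verify \eqref{eq:growth}. Implied constants below depend only on $n$ and $\lambda$.

Fix $p$ and $s\leq r$. Put $r_k=(1-\frac1{4\lambda})^kr$ and $B_k=B(pe_{r_k},r_k/(2\lambda))$. Let $m$ be the first index with $r_m\leq s$, so that $m+1\lesssim1+\log(r/s)$. The intersection $B_k\cap B_{k+1}$ contains the ball $B(pe_{r_{k+1}},r_k/(4\lambda))$. The ball $\lambda B_k$ lies in the shell $r_k/2<d(p,\cdot)<3r_k/2$, so $\sum_k\nu(\lambda B_k)\lesssim1$. By \eqref{eq:means} and H\"older's inequality,
\[
|u_{B_0}-u_{B_m}|\lesssim A\sum_{k=0}^m\nu(\lambda B_k)^\alpha\lesssim A(m+1)^{1-\alpha}.
\]
Comparison with the means over $B(p,2r)$ and $B(p,2s)$ gives $|u(p,r)-u_{B_0}|\lesssim A$ and $|u(p,s)-u_{B_m}|\lesssim A$. Hence
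\[
|u(p,s)-u(p,r)|\lesssim A\big(1+\log(r/s)\big)^{1-\alpha}.
\]
This implies \eqref{eq:growth} with $\gamma=1/2$ and $b=b(n,\lambda,A,\alpha)$.
\end{proof}

\subsection{From Doubling to the Growth Condition}

We turn to Theorem \ref{thm:general}. That (i) implies (ii) was noted after \eqref{eq:vol}.

To prove that (ii) implies (iii), we use the local John--Nirenberg lemma for doubling metric measure spaces \cite[Chapter 3]{BB} in the following form. There are $\lambda_0>0$ and $C_0\geq1$, depending only on $n$, such that if $\osc(u,B')\leq\lambda_0$ for all balls $B'\subset C_0B_0$, then
\[
\int_{B_0}e^{Q|u-u_{B_0}|}\leq C_0|B_0|.
\]

Let $D$ be the doubling constant of $\omega$, and write $\omega(E)=\int_E\omega$. Implied constants in this subsection depend only on $n$, $A$, $\alpha$ and $D$.

Choose an integer $k\geq1$ with $A(2/k)^\alpha\leq\lambda_0$. The ball $B(p,r)$ contains the $k$ disjoint balls $B(pe_{ir/k},r/(2k))$, $0\leq i<k$. One of them, say $B(y,r/(2k))$, has $\nu$-mass at most $1/k$. If $B'$ is a ball contained in $B(y,r/(4k^2))$, then $kB'\subset B(y,r/(2k))$. So \eqref{eq:class} with $L=k$ gives $\osc(u,B')\leq\lambda_0$.

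Let $B_0=B(y,r/(4k^2C_0))$. Using in turn doubling, the John--Nirenberg lemma, and \eqref{eq:means} with $\osc(u,B(p,r))\leq2A$, we obtain
\begin{equation}\label{eq:ainfty}
\omega(B(p,r))\lesssim\omega(B_0)\lesssim r^Qe^{Qu_{B_0}}\lesssim r^Qe^{Qu(p,r)}.
\end{equation}

Next, the ball $B(pe_{3s},s)$ lies in $B(p,4s)\setminus B(p,s)$, and its $\omega$-measure is at least $D^{-2}\omega(B(p,s))$. Thus $\omega(B(p,4s))\geq(1+D^{-2})\,\omega(B(p,s))$. Iterating, we find
\[
\omega(B(p,s))\leq2(s/r)^\zeta\,\omega(B(p,r))\quad\text{for }s\leq r,\qquad\zeta=\log_4(1+D^{-2})\in(0,\tfrac12].
\]
By Jensen's inequality and \eqref{eq:ainfty},
\[
s^Qe^{Qu(p,s)}\lesssim\omega(B(p,s))\lesssim(s/r)^\zeta\,r^Qe^{Qu(p,r)}.
\]
Taking logarithms gives \eqref{eq:growth} with $\gamma=1-\zeta/Q$.

\subsection{Conclusion of the Proof of Theorem \ref{thm:general}}

Assume (iii). Fix an integer $m\geq1$, run the construction of Section \ref{sec:level} with $R=m$, and put
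\[
F=G_0\circ G_1\circ\dots\circ G_{m-1}.
\]
This mapping is quasiconformal. Given $p$, let $p_m=p$ and $p_j=G_j(p_{j+1})$. For $p$ outside a finite set, \eqref{eq:step} holds for $G_j$ at $p_{j+1}$ for every $j<m$. The differences $U_{j+1}(p_{j+1})-U_j(p_j)$ telescope, so the chain rule and \eqref{eq:sigma} give
\[
D_HF(p)\in\Sigma\big(U_m(p)-u(p_0,R),\;c_3A\big),\qquad c_3=c_2\sum_{j\geq0}(j+1)2^{-j\alpha}.
\]
By (Q1), $F$ is $e^{2c_3A}$-quasiconformal.

We have $d(p_0,p)\leq\sum_j2^{-j}R/5\leq2R/5$. So if $\|p\|<R/2$, then $\|p_0\|<R$, and \eqref{eq:hor} with $j=0$ gives $|u(p_0,R)-u(0,R)|\leq CA$.

Let $f_m$ be $\delta_{\exp u(0,R)}\circ F$ followed by the left translation that makes $f_m(0)=0$, and let $\omega_m=e^{QU_m}$. By (Q1) there is $c=c(n,\alpha,\gamma,b)$ such that $f_m$ is $e^{cA}$-quasiconformal and
\begin{equation}\label{eq:approx}
e^{-cA}\omega_m\leq J_{f_m}\leq e^{cA}\omega_m\qquad\text{almost everywhere on }B(m/2).
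\end{equation}
Here $U_m(p)$ is the mean of $u$ over a ball centered at $p$ of radius at most $m2^{-m}$. By the Lebesgue differentiation theorem, $\omega_m\to\omega$ almost everywhere.

We claim that $\omega$ is locally integrable and that $\omega_m\to\omega$ in $L^1_{\mathrm{loc}}$. Fix a ball $B$, and let $m$ be large enough that $B\subset B(m/2)$. By (Q3) and H\"older's inequality there is $\eta>0$, independent of $m$, such that
\[
\int_EJ_{f_m}\leq\frac12\int_BJ_{f_m}\qquad\text{whenever }E\subset B\text{ and }|E|\leq\eta|B|.
\]
By Egorov's theorem there are such a set $E$ and a number $T$ with $\omega_m\leq T$ on $B\setminus E$ for all large $m$. Then \eqref{eq:approx} gives $\int_BJ_{f_m}\leq2e^{cA}T|B|$. By (Q3) again, the functions $J_{f_m}$ are bounded in $L^\theta(B)$, and hence so are the $\omega_m$. As $\theta>1$, this bound and the pointwise convergence prove the claim.

In particular, $\int_{B(1)}J_{f_m}$ stays bounded away from $0$ and $\infty$. By (Q4), a subsequence of $(f_m)$ converges to an $e^{cA}$-quasiconformal mapping $f$. Multiplying \eqref{eq:approx} by a nonnegative $\xi\in C_0^\infty$, integrating, and passing to the limit gives
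\[
e^{-cA}\int\xi\omega\leq\int\xi J_f\leq e^{cA}\int\xi\omega.
\]
Therefore $e^{-cA}\omega\leq J_f\leq e^{cA}\omega$ almost everywhere. \qed

\section{Weighted Sub-Riemannian Metrics}\label{sec:metric}

For continuous $u:\mH\to\mR$, let $\rho_u$ be the Carnot--Carath\'eodory distance of $e^{2u}g_0$. It is a length metric that induces the usual topology, and
\begin{equation}\label{eq:inf}
\rho_u(p,q)/\rho(p,q)\to e^{u(p)}\qquad\text{as }q\to p.
\end{equation}
For $n=1$, the ``if'' part of the next statement is contained in \cite[Section 8]{Au}. Since our weights do not vanish, a short proof is available.

\begin{pro}\label{pro:bilip}
Let $u:\mH\to\mR$ be continuous. Then $(\mH,\rho_u)$ is bi-Lipschitz equivalent to $(\mH,\rho)$ if and only if $e^{Qu}$ is comparable to a quasiconformal Jacobian. The bi-Lipschitz constant depends only on $n$ and the constants in \eqref{eq:comp}.
\end{pro}

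\begin{proof}
Suppose that $J_f\simeq e^{Qu}$. By \eqref{eq:vol}, \eqref{eq:inf} and the continuity of $u$, each point $p$ has a neighborhood in which
\begin{equation}\label{eq:local}
\rho(f(p),f(q))\simeq e^{u(p)}d(p,q)\simeq\rho_u(p,q),
\end{equation}
with constants independent of $p$. A mapping defined on a length space whose pointwise Lipschitz constant is at most $L$ at every point is $L$-Lipschitz. Applying this to $f$ and to $f^{-1}$ shows that $f:(\mH,\rho_u)\to(\mH,\rho)$ is bi-Lipschitz.

Conversely, by \eqref{eq:inf}, a bi-Lipschitz homeomorphism $f:(\mH,\rho_u)\to(\mH,\rho)$ satisfies \eqref{eq:local} for $q$ near $p$. Hence $H_f$ is bounded and $J_f\simeq e^{Qu}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geom}]
Let $u=\frac12\Lambda_\mu$. In \eqref{eq:formula}, take $g$ to be the identity and $r=1$, divide by $\log(1/s)$, and let $s\to0$. Since $u(p,s)$ stays bounded, we get $\mu(\{p\})=0$ for every $p$. The theorem now follows from Proposition \ref{pro:bilip} and parts (a) and (b) of Theorem \ref{thm:sharp}.
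\end{proof}

Proposition \ref{pro:bilip} applies equally to every continuous function covered by Theorem \ref{thm:general} or Corollary \ref{cor:sob}.

\begin{rem}\label{rem:euclid}
All the arguments apply in $\mR^N$, $N\geq2$. One takes $Q=N$, replaces $n+1$ by $N/2$ and $D_H$ by the ordinary differential, and lets $\Phi_a$ be the flow of the field $\chi(x)x$. The facts in Section \ref{sec:qc} are then classical \cite{Va,He,BHS2}. The only change is that the limit in (Q4) is $K^{N-1}$-quasiconformal, which affects only the value of $c$. The threshold $2$ for $e^{N\Lambda_\mu/2}$ is the threshold $1$ in the normalization of \cite{BHS2,W1}. In particular, if $\nabla u\in L^N(\mR^N)$, then $e^{Nu}$ is comparable to a quasiconformal Jacobian, with constants depending only on $N$ and $\|\nabla u\|_{L^N}$.
\end{rem}

\end{document}
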